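\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}

\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\OO}{\mathcal O}
\newcommand{\D}{\mathfrak D}
\newcommand{\B}{\mathfrak B}
\newcommand{\inv}{^{-1}}

\title[The free field and small matrices]{Rational expressions in the free field and matrices of small size}
\author{Claude}
\date{Autonomous unpublished manuscript}

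\begin{document}

\begin{abstract}
We prove that a rational expression of length $s$ that is nonzero in the free skew field is invertible on matrices of size $(\log s)^{O(\log\log s)}$. The bound of Derksen and Makam is linear in $s$, and a size of order $\log s$ is necessary. We obtain the same bound for rational series of Hankel rank $s$. Finally, we solve the word problem for straight-line programs in the free field in randomized quasipolynomial time.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

Let $k$ be a field and $X$ a finite set of noncommuting variables. An element of the free (skew) field on $X$ is usually given by a rational expression, and the simplest way to find out whether it is zero is to substitute matrices for the variables. By a theorem of Amitsur \cite{Ami66}, this works if the matrices are large enough. Small matrices can mislead. For instance,
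\[
(xy-yx)^2\,z\,(xy-yx)^{-2}-z
\]
is nonzero in the free field, yet it vanishes on $2\times2$ matrices wherever it is defined. This paper is concerned with the question that results.
\begin{center}
\emph{How large must the matrices be to test an expression of length $s$?}
\end{center}

The word problem in the free field was first solved by Cohn \cite{Coh73}. Other solutions were given by Cohn and Reutenauer \cite{CR99}, and by Lauve and Reutenauer \cite{LR13}, who point to the high complexity of these methods. Hrube\v s and Wigderson \cite{HW15} reduced the question above to one in invariant theory, and Derksen and Makam \cite{DM17} then showed that size $O(s)$ suffices. There are now deterministic polynomial-time algorithms \cite{GGOW20,IQS18} and explicit lists of test matrices \cite{ACM24,OAI26}, but these do not bring the size of the matrices down. In the other direction, the Amitsur--Levitzki identity \cite{AL50} forces only a size of order $\log s$. (See Appendix \ref{sec: sharp}.)

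We show that the truth is close to this lower bound. Our main result is Theorem \ref{th: main} of Section \ref{sec: expressions}: \emph{over every field, an expression of length $s$ that is nonzero in the free field is defined and invertible on matrices of size $(\log s)^{O(\log\log s)}$.} The implied constant depends only on the characteristic. Neither the number of variables nor the nesting of inverses is restricted.

Along the way we treat rational series (Section \ref{sec: series}). Bogdanov and Wee \cite{BW05} conjectured that a branching program computing an identity of $d\times d$ matrices has size exponential in $d$. The closest result we know is due to Arvind, Joglekar, Mukhopadhyay and Raja \cite{AJMR19}, who prove that such an identity has exponentially many monomials. Theorem \ref{th: series} says that \emph{a nonzero series of Hankel rank $n$ is nonzero on matrices of size $(\log n)^{O(\log\log n)}$.} The conjecture asks for $O(\log n)$, and we do not prove it. Consequences for identities of matrices and for the word problem appear in Section \ref{sec: applications}.

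Both proofs rest on one idea. Suppose that a problem splits into a lower and an upper half, each of which can be solved with matrices of size $N$. A tensor product solves the whole problem in size $N^2$. In characteristic $p$, however, the lower half can be solved inside a Weyl algebra, where every nonzero element is a \emph{scalar} matrix to leading order. The same $N$ dimensions are then free to be used again by the upper half. Scalars commute, and this creates cancellations, but a logarithmic number of independent copies (``colors'') at each of a logarithmic number of steps removes them. The cost of joining the halves thus falls from a factor $N$ to a polylogarithmic factor. Characteristic zero follows by reduction modulo a prime.

\section{The Free Field, Pencils, and the Weyl Algebra}\label{sec: prelims}

Logarithms are to base $2$, and $[c]=\{1,\dotsc,c\}$. We write $\Omega$ for an algebraically closed field of infinite transcendence degree over the field of constants in use, and we enlarge it as needed. We often use the following fact: if $k$ is infinite and $K\supseteq k$, then a $k$-subspace of $K^m$ that spans $K^m$ over $K$ is Zariski dense.

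\subsection{The free field}\label{sec: free field}
A \emph{rational expression} is built from letters and scalars by sums, products and inverses. Its \emph{length} is the number of nodes in its syntax tree, and its \emph{height} is the largest number of nested inverses. It is \emph{valid} if it can be evaluated in the free field without inverting zero. We need only the following description of the free field; see \cite{Ami66}, \cite[Ch.~7]{Coh95} and \cite[Sec.~2]{KVV12}.

\begin{theo}[Amitsur]\label{th: Amitsur}
An expression is valid if and only if it is defined at some tuple of square matrices over an extension field of $k$. Two valid expressions represent the same element of the free field if and only if they agree at every such tuple where both are defined.
\end{theo}

\subsection{Rational series}\label{sec: hankel}
Let $f=\sum_w(f,w)w$ be a series over the free monoid $X^*$. Its \emph{translates} are given by $(u\inv f,w)=(f,uw)$ and $(fv\inv,w)=(f,wv)$. Its \emph{Hankel rank} is the rank of the matrix $\bigl((f,uv)\bigr)_{u,v\in X^*}$. By a theorem of Fliess, this is the least dimension of a linear representation of $f$ \cite[Ch.~2]{BR11}. In particular it is a lower bound for the number of nodes of a branching program for $f$; compare \cite{Nis91}.

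Suppose that $f$ has Hankel rank at most $n$. Then so does each linear combination of its left translates, and each linear combination of its right translates. If $f\ne0$, then its support contains a word of length less than $n$ \cite[Ch.~2]{BR11}.

A polynomial is an \emph{identity of size $d$} if it vanishes on $\Mat_d(\Omega)^X$. A series is \emph{nonzero in size $d$} if one of its homogeneous components is not an identity of size $d$. It is then nonzero in every larger size, as one sees by padding with zeros.

\subsection{Pencils over division algebras}\label{sec: pencils}

\subsubsection{Bases and points}
A \emph{base} is a division algebra $E$ of finite dimension $a^2$ over its center $k$, where $k$ is infinite. We call $a$ the \emph{degree} of $E$ and identify $E\otimes_k\Omega$ with $\Mat_a(\Omega)$. A \emph{point of multiplicity $r$} is a tuple $Z=(Z_x)_{x\in X}$ in $E\otimes_k\Mat_r(K)$, for some field $K\supseteq k$. After splitting $E$, the $Z_x$ are matrices of size $ar$, and $q\in E$ acts as $q\otimes I_r$. Determinants are taken in this sense.

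A \emph{pencil of size $n$} over a ring $E$ is an expression
\[
M=Q_1+\sum_{x\in X}Q_x\,x\qquad(Q_1,Q_x\in\Mat_n(E)).
\]
Constants always stand to the left of letters: to form $M(Z)$, multiply each entry of $Q_x$ on the right by $Z_x$. A pencil over a base is \emph{$r$-full} if it is invertible at some point of multiplicity $r$, and \emph{full} if it is $r$-full for some $r$. Finitely many $r$-full pencils are invertible at a common point of multiplicity $r$. By taking direct sums, an $r$-full pencil is $rr'$-full for all $r'\geq1$.

\subsubsection{Schur complements}
The \emph{corner} $M^\circ$ of a square matrix or pencil is obtained by deleting its last row and column. The empty matrix counts as invertible, with determinant $1$. If $M=\left(\begin{smallmatrix}M^\circ&b\\ b'&b''\end{smallmatrix}\right)$ is a matrix over a ring and $M^\circ$ is invertible, put
\begin{equation}\label{eq: Rvw}
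R=\begin{pmatrix}(M^\circ)\inv&0\\0&0\end{pmatrix},\qquad
v=\begin{pmatrix}-(M^\circ)\inv b\\1\end{pmatrix},\qquad
w=\begin{pmatrix}-b'(M^\circ)\inv&1\end{pmatrix}.
\end{equation}
The \emph{Schur complement} $G=b''-b'(M^\circ)\inv b$ is invertible exactly when $M$ is. For every column $u$ we have
\begin{equation}\label{eq: MR}
Mv=\begin{pmatrix}0\\G\end{pmatrix}\qquad\text{and}\qquad MRu=u-\begin{pmatrix}0\\wu\end{pmatrix}.
\end{equation}
If $1+R\Delta$ is invertible, then so is the corner of $M+\Delta$. Applying $M+\Delta$ to $(1+R\Delta)\inv v$ and using \eqref{eq: MR}, we find that its Schur complement is
\begin{equation}\label{eq: perturb}
G+w\Delta(1+R\Delta)\inv v .
\end{equation}

\subsubsection{Cyclic extensions of a base}\label{sec: cyclic}
Let $t_1,\dotsc,t_c$ be disjoint nonempty tuples of indeterminates, all of the same length, and let $\sigma$ permute these tuples cyclically. The skew polynomial ring $E[t_1,\dotsc,t_c][u;\sigma]$ is a domain that is finite over its center. Its ring of central fractions $E^{(c)}$ is a base of degree $ac$, with center $k(t_1,\dotsc,t_c)^\sigma(u^c)$. We split it inside $E\otimes\Mat_c(\Omega)$ in the usual way: $u$ goes to a transcendental multiple of a cyclic permutation matrix, and
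\begin{equation}\label{eq: split}
q(t_1)\longmapsto\diag\bigl(q(t_1),\dotsc,q(t_c)\bigr)\qquad\text{for }q(t_1)\in E\otimes k(t_1).
\end{equation}
The next lemma is a form of the regularity lemma of \cite{IQS17}, with the same proof.

\begin{lemm}\label{th: regular}
Let $M$ be a pencil over a base $E$.
\begin{enumerate}
\item[(a)] If, at some point of multiplicity $r$, the corner of $M$ is invertible and the Schur complement is nonzero, then $M$ is $r$-full.
\item[(b)] If $M$ is full, then its corner is full after a permutation of the rows.
\end{enumerate}
\end{lemm}

\begin{proof}
The division ring $E^{(r)}$ contains $E$ and spans $\Mat_{ar}(\Omega)$. So the points with all $Z_x\in E^{(r)}$ are Zariski dense among the points of multiplicity $r$. At such a point a nonzero Schur complement is invertible, which proves (a). For (b), take such a point with $M(Z)$ invertible. Over a division ring, the first $n-1$ columns of an invertible $n\times n$ matrix contain $n-1$ independent rows.
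\end{proof}

\subsection{The Weyl algebra in positive characteristic}\label{sec: weyl}
The facts in this subsection are classical; see \cite{Rev73}. Let $k$ be infinite of characteristic $p>0$, and let $N=p^e$ with $e\geq1$. Let $\W$ be the $k[\hbar]$-algebra generated by $\xi=(\xi_1,\dotsc,\xi_{2e})$, where $\xi_{e+i}\xi_i-\xi_i\xi_{e+i}=\hbar$ for $i\in[e]$ and all other pairs of generators commute. It is free over $k[\hbar]$, the elements $\xi_i^p$ are central, and $\W/\hbar\W=k[\xi]$ is a commutative polynomial ring. Write $\bar q$ for the class of $q\in\W$ modulo $\hbar$.

Let $t_1,t_2,\dotsc$ be $2e$-tuples in $\Omega$ whose coordinates are algebraically independent over $k$. On the $N$-dimensional space $\Omega[z_1,\dotsc,z_e]/(z_1^p,\dotsc,z_e^p)$ we have the multiplications $z_i$ and the derivations $\partial_i$. Together they generate $\Mat_N(\Omega)$. Define representations $\rho_j\colon\W\to\Mat_N(\Omega[[\tau]])$ by
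\[
\hbar\mapsto\tau^2,\qquad \xi_i\mapsto t_{j,i}+\tau z_i,\qquad \xi_{e+i}\mapsto t_{j,e+i}+\tau\partial_i .
\]

\begin{lemm}\label{th: weyl}
{\rm(a)} For $q\in\W$ we have $\rho_j(q)\equiv\bar q(t_j)\,I_N\pmod\tau$.

{\rm(b)} For every $m$, the image of $(\rho_1,\dotsc,\rho_m)$ is Zariski dense in $\Mat_N\bigl(\Omega((\tau))\bigr)^m$.
\end{lemm}

\begin{proof}
Part (a) holds for the generators. For (b), the $\Omega((\tau))$-span of the image is a subalgebra. It contains the image of $\xi_1^p$, which is a tuple of distinct scalars, so it contains the $m$ primitive central idempotents. In each component it contains all the $z_i$ and $\partial_i$. Hence it is everything.
\end{proof}

\section{Rational Series on Small Matrices}\label{sec: series}

Our first result concerns series. It is also the starting point of the induction in Section \ref{sec: expressions}.

\begin{theo}\label{th: series}
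There is a constant $C$, depending only on the characteristic of $k$, with the following property. For $n\geq4$, every nonzero series of Hankel rank at most $n$ is nonzero in each size $d\geq(\log n)^{C\log\log n}$.
\end{theo}

Section \ref{sec: colors} bounds the number of colors that we need. Section \ref{sec: squaring} uses the Weyl algebra to pass from degree $D$ to degree $D^2$, and completes the proof.

\subsection{Identifying variables}\label{sec: colors}
We say that a tensor in $V_1\otimes\dotsb\otimes V_m$ has \emph{width at most $n$} if, for each $j$, it has rank at most $n$ as an element of $(V_1\otimes\dotsb\otimes V_j)\otimes(V_{j+1}\otimes\dotsb\otimes V_m)$. The following lemma is close in spirit to rank concentration \cite{ASS13} and to the rank bounds for multiples of products of linear forms in \cite{FSTW21}. The index $j$ of a tuple $t_j$ is called its \emph{color}.

\begin{lemm}\label{th: colors}
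Let $t_1,t_2,\dotsc$ be disjoint tuples of indeterminates of the same length, let $y$ be a further tuple (possibly empty), and put $K=k(t_1,\dotsc,t_c,y)$. Let $F\in K^{\otimes_km}$ be nonzero, of width at most $n$. Then there are injections
\[
\gamma_1,\dotsc,\gamma_m\colon[c]\longrightarrow\bigl[\,c+\lceil\log m\rceil\lfloor\log n\rfloor\,\bigr]
\]
such that $F$ gives a nonzero rational function when, in its $j$th factor, each $t_i$ is replaced by $t_{\gamma_j(i)}$ and $y$ is replaced by a new copy $y^{(j)}$.
\end{lemm}

\begin{proof}
Regard $F$ as a rational function in $m$ disjoint sets of variables. We never identify two variables of the same factor, so no denominator will vanish.
\smallskip

\emph{(i):\, Two factors.\,} Write $F=\sum_{l\le n}F_l(t,y)F_l'(t',y')$. Choose a maximal set $I\subseteq[c]$ such that $F$ stays nonzero after setting $t_i'=t_i$ for all $i\in I$. Make these substitutions, and let $J=[c]\setminus I$. For $i\in J$ take two new tuples of indeterminates $u_i$ and $u_i'$. For $A,B\subseteq J$, let $F_{A,B}$ be the result of the further substitutions
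\[
t_i=\begin{cases}u_i&i\in A\\u_i'&i\notin A\end{cases}
\qquad\text{and}\qquad
t_i'=\begin{cases}u_i'&i\in B\\u_i&i\notin B\end{cases}
\qquad(i\in J).
\]
If $A=B$, this only renames variables, so $F_{A,A}\ne0$. If $A\neq B$, then $t_i=t_i'$ for some $i\in J$, so $F_{A,B}=0$ by maximality. The matrix $(F_{A,B})$ has rank at most $n$. Hence $2^{|J|}\le n$, and the two factors together use $c+|J|\le c+\lfloor\log n\rfloor$ colors.
\smallskip

\emph{(ii):\, The general case.\,} Induct on $m$, over all fields at once; the case $m=1$ is trivial. Split the factors into two consecutive groups of at most $\lceil m/2\rceil$ each. Apply the lemma to the first group, treating the variables of the second as constants. Then apply it to the second group, with a new set of colors, treating the variables of the first as constants. Each group now uses at most $c+(\lceil\log m\rceil-1)\lfloor\log n\rfloor$ colors, and the rank between the groups is still at most $n$. Apply (i) to the two groups.
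\end{proof}

\subsection{Squaring the degree}\label{sec: squaring}

\begin{prop}\label{th: squaring}
Let $k$ have characteristic $p>0$. Let $i\geq0$, put $D_i=2^{2^i}$, and let $c$ be a power of $p$ with
\begin{equation}\label{eq: c}
c>\log^2(c^iD_i\,n).
\end{equation}
Then a nonzero homogeneous polynomial $f$ of degree less than $D_i$ and Hankel rank at most $n$ is not an identity of size $c^{i+1}$.
\end{prop}

\begin{proof}
We induct on $i$, for all fields of characteristic $p$ and all alphabets at once. If $i=0$, then $f$ has degree at most $1$ and the claim is clear. Let $i\geq1$, and put $D=D_{i-1}$ and $N=c^i$. We may assume that $k$ is algebraically closed. Write $\deg f=\mu D+l_\mu$ with $0\le\mu,l_\mu<D$, and put $l_0=\dotsb=l_{\mu-1}=D-1$. For each word $w=x_1\dotsb x_\mu$ of length $\mu$, define
\[
f_w=\sum_{u_0,\dotsc,u_\mu\in X^*}(f,\,u_0x_1u_1\dotsb x_\mu u_\mu)\;u_0\otimes\dotsb\otimes u_\mu .
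\]

\emph{(i):\, The lower half.\,} We claim that there are a word $w$ and tuples $Z_0,\dotsc,Z_\mu$ of $N\times N$ matrices such that $f_w(Z_0,\dotsc,Z_\mu)\neq0$ in $\Mat_N(k)^{\otimes(\mu+1)}$. Since the $Z_j$ may be rescaled separately, it suffices to treat the component of $f_w$ of multidegree $(l_0,\dotsc,l_\mu)$.

Start with $g_0=f$. Suppose that $g_j$ is a nonzero homogeneous linear combination of left translates of $f$, of degree $\deg f-jD$. Choose a word $v$ such that $g_jv\inv$ is nonzero of degree $l_j$. This polynomial has Hankel rank at most $n$ and degree less than $D$. By induction there are a tuple $Z_j$ and a linear form $\phi_j$ on $\Mat_N(k)$ with $\phi_j\bigl((g_jv\inv)(Z_j)\bigr)\ne0$. That number is the coefficient of $v$ in
\[
g_j'=\sum_{|u|=l_j}\phi_j\bigl(u(Z_j)\bigr)\,u\inv g_j .
\]
If $j<\mu$, choose a letter $x_{j+1}$ with $g_{j+1}=x_{j+1}\inv g_j'\neq0$ and continue. The nonzero scalar $g_\mu'$ is the value of $\phi_0\otimes\dotsb\otimes\phi_\mu$ on the component in question, which proves the claim.
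\smallskip

\emph{(ii):\, Passing to scalars.\,} Let $\W$ be the Weyl algebra for this $N$. By (i) and Lemma \ref{th: weyl}(b), there is a single tuple $A\in\W^X$ such that the elements
\[
f_w(A,\dotsc,A)\in\W^{\otimes(\mu+1)}\qquad(|w|=\mu)
\]
are not all zero; here the tensor product is over $k[\hbar]$. Let $\hbar^\nu$ be the largest power of $\hbar$ dividing all of them. Let $F_w\in k[\xi]^{\otimes(\mu+1)}$ be the reduction of $\hbar^{-\nu}f_w(A,\dotsc,A)$ modulo $\hbar$.

Regard the family $(F_w)$ as one tensor in $k[\xi]\otimes kX\otimes k[\xi]\otimes\dotsb\otimes kX\otimes k[\xi]$. It has width at most $n$. Indeed, a factorization $(f,uv)=\sum_{l\le n}\alpha_l(u)\beta_l(v)$ of the Hankel matrix gives this bound for the family $(f_w)$, hence for its value at $A$. The bound is expressed by the vanishing of minors, so it survives division by $\hbar^\nu$ and reduction.

By Lemma \ref{th: colors} and \eqref{eq: c}, there are a word $w$ and colors $\gamma_0,\dotsc,\gamma_\mu\in[c]$ with $F_w(t_{\gamma_0},\dotsc,t_{\gamma_\mu})\neq0$. From now on we keep $\gamma_0$ and $\gamma_\mu$ fixed.
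\smallskip

\emph{(iii):\, The upper half.\,} Take new letters $x^{\gamma\gamma'}$ for $x\in X$ and $\gamma,\gamma'\in[c]$, and put
\[
g=\sum_{w=x_1\dotsb x_\mu}\ \sum_{\gamma_1,\dotsc,\gamma_{\mu-1}\in[c]}F_w(t_{\gamma_0},\dotsc,t_{\gamma_\mu})\;x_1^{\gamma_0\gamma_1}\dotsb x_\mu^{\gamma_{\mu-1}\gamma_\mu}.
\]
This is a nonzero homogeneous polynomial over $\Omega$ of degree $\mu<D$. In its Hankel matrix, the rows indexed by words of length $j$ have rank at most $n$ for each value of $\gamma_j$. So its Hankel rank is at most $n'=cDn$. Since $c^{i-1}D_{i-1}n'=c^iD_in$, the induction hypothesis applies. Thus $g(Y)\ne0$ for some matrices $Y_x^{\gamma\gamma'}\in\Mat_N(\Omega)$.
\smallskip

\emph{(iv):\, Joining the halves.\,} Let $Y_x$ be the $c\times c$ block matrix $(Y_x^{\gamma\gamma'})$, let $\varepsilon$ be an indeterminate, and put
\[
Z_x=\diag\bigl(\rho_1(A_x),\dotsc,\rho_c(A_x)\bigr)+\varepsilon Y_x .
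\]
Consider the coefficient of $\varepsilon^\mu$ in block $(\gamma_0,\gamma_\mu)$ of $f(Z)$. It is the sum, over $w$ and $\gamma_1,\dotsc,\gamma_{\mu-1}$, of the images of $f_w(A,\dotsc,A)$ under the $k[\hbar]$-linear maps
\[
q_0\otimes\dotsb\otimes q_\mu\longmapsto\rho_{\gamma_0}(q_0)\,Y_{x_1}^{\gamma_0\gamma_1}\,\rho_{\gamma_1}(q_1)\dotsb Y_{x_\mu}^{\gamma_{\mu-1}\gamma_\mu}\,\rho_{\gamma_\mu}(q_\mu).
\]
By Lemma \ref{th: weyl}(a), this sum is $\tau^{2\nu}\bigl(g(Y)+O(\tau)\bigr)$, which is nonzero. So $f$ is not an identity of size $cN=c^{i+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th: series}]
Let $f$ be the nonzero homogeneous component of least degree. Its degree is less than $n$. Its Hankel matrix consists of at most $n$ blocks taken from the Hankel matrix of the series, so its Hankel rank is at most $n^2$.

In characteristic $p$, take $i=\lceil\log\log n\rceil$, so that $n\le D_i\le n^2$. Let $c$ be the least power of $p$ exceeding $C_0\log^2n$, where $C_0$ is a large absolute constant. Then $i\le\log c$, and
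\[
\log(c^iD_in^2)\le\log^2c+4\log n<\sqrt c .
\]
By Proposition \ref{th: squaring}, $f$ is not an identity of size $c^{i+1}\le(pC_0\log^2n)^{i+1}$.

In characteristic zero, the coefficients of $f$ lie in a finitely generated field. Such a field has a discrete valuation of residue characteristic $2$: extend the $2$-adic valuation to a transcendence basis by Gauss's rule, and then to the remaining finite extension. Scale $f$ so that its coefficients are integral and one of them is a unit. The reduction of $f$ is nonzero and has Hankel rank at most $n^2$. If $f$ vanished on generic $d\times d$ matrices, then so would its reduction. So the bound for $p=2$ applies.
\end{proof}

\section{Rational Expressions on Small Matrices}\label{sec: expressions}

We now come to the main result.

\begin{theo}\label{th: main}
Let $p$ be the characteristic of $k$ if this is positive, and any prime otherwise. There is a constant $C$, depending only on $p$, such that for each $s\geq4$ some power $d$ of $p$ with
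\[
d\le(\log s)^{C\log\log s}
\]
has the following property. Every valid expression of length at most $s$ that is nonzero in the free field is defined and invertible on a nonempty Zariski open set of tuples of $d\times d$ matrices.
\end{theo}

Here we halve the number of nested inverses, where before we halved the logarithm of the degree. Section \ref{sec: towers} encodes nested inverses by towers of pencils. Sections \ref{sec: colored} and \ref{sec: models} show how to pass to scalars in a tower, and Section \ref{sec: halving} carries out the induction.

\subsection{Towers of pencils}\label{sec: towers}

\begin{defi}\label{def: tower}
A \emph{tower} of size $n$ and height $h$ over a base $E$ is a sequence $\T_0,\dotsc,\T_h$ of finite (possibly empty) families of full pencils of size at most $n$, subject to two conditions. First, the pencils in $\T_0$ are constant. Second, for each $M\in\T_j$ with $j\geq1$, there is a list $M_1,\dotsc,M_l$ of pencils from $\T_0,\dotsc,\T_{j-1}$ such that
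\begin{equation}\label{eq: tower}
\det M^\circ(Z)=\det M_1(Z)\dotsb\det M_l(Z)\qquad\text{at every point }Z.
\end{equation}
The list may be empty or contain repetitions. The tower is \emph{$r$-full} if all its pencils are.
\end{defi}

\begin{lemm}\label{th: expression tower}
Let $k$ be infinite. To a valid expression $\varphi$ of length $s$ and height $h$ corresponds a tower over $k$, of size $2s$ and height $h$, whose pencils are all invertible at $Z$ if and only if $\varphi$ is defined at $Z$.
\end{lemm}

\begin{proof}
We use the standard representations $\psi=\lambda L_\psi\inv\rho$ of the subexpressions $\psi$, with $\lambda$ and $\rho$ constant \cite{CR99,HW15}. For a letter or scalar $y$, a sum, a product and an inverse, the pencils are, respectively,
\[
\begin{pmatrix}1&-y\\0&1\end{pmatrix},\qquad
\begin{pmatrix}L_1&0\\0&L_2\end{pmatrix},\qquad
\begin{pmatrix}L_1&-\rho_1\lambda_2\\0&L_2\end{pmatrix},\qquad
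\begin{pmatrix}L_\psi&\rho\\\lambda&0\end{pmatrix}.
\]
The last one has corner $L_\psi$ and Schur complement $-\psi$. Moreover, $\det L_\psi$ is the product of the $\det L_\chi$ over the maximal subexpressions $\chi$ of $\psi$ that are inverses. Let $\T_j$ consist of the $L_\chi$ for which $\chi$ is an inverse of height $j$. The last assertion of the lemma follows by induction on $\varphi$, and the pencils are full by Theorem \ref{th: Amitsur}.
\end{proof}

Hrube\v s and Wigderson \cite{HW15} showed that rational expressions can be balanced. The weaker statement below is enough for us, and we include its short proof.

\begin{lemm}\label{th: balance}
Every valid expression of length $s$ represents the same element as a valid expression of height at most $2(\lfloor\log s\rfloor+1)$ and length at most $(24s^2)^{\lfloor\log s\rfloor+1}$.
\end{lemm}

\begin{proof}
Replace each subexpression that represents zero by the scalar $0$. Walk from the root to a leaf $y$, always entering a longest child. The subexpressions $\alpha$ hanging off this path have length at most $s/2$. Rewrite them by induction, with lengths at most $\Lambda$, say.

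Going back up, write the current value as $z=PQ\inv$, starting with $(P,Q)=(y,1)$. The operations $z+\alpha$, $\alpha z$, $z\alpha$ and $z\inv$ replace $(P,Q)$ by
\[
(P+\alpha Q,\,Q),\qquad(\alpha P,\,Q),\qquad(P,\,\alpha\inv Q),\qquad(Q,\,P).
\]
A factor $\alpha$ of a product is nonzero, and $Q$ stays nonzero. So the final pair is a product of at most $s$ matrices with two rows, whose entries are among $0,1,y,\alpha^{\pm1}$. Expand this product by repeated halving. The resulting expression for $PQ\inv$ has length at most $8s^2(\Lambda+2)\le24s^2\Lambda$, and its height exceeds that of the $\alpha$ by at most $2$.
\end{proof}

\subsection{Colored points}\label{sec: colored}
Let $E$ be a base with center $\kappa$, let $\xi$ be a nonempty tuple of indeterminates, and let $E(\xi)$ be the division ring $E\otimes_\kappa\kappa(\xi)$. Fix algebraically independent copies $t_1,t_2,\dotsc$ of $\xi$ in $\Omega$. A \emph{colored point} $P$ consists of a list of colors $\gamma_1,\dotsc,\gamma_d$ and a tuple $(Y_x)$ in $E\otimes\Mat_d(\Omega)$. We evaluate a pencil over $E(\xi)$ at $P$ by
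\[
x\mapsto Y_x,\qquad q(\xi)\mapsto\diag\bigl(q(t_{\gamma_1}),\dotsc,q(t_{\gamma_d})\bigr).
\]
The pencil is \emph{$c$-colorable} if it is invertible at a colored point with colors in $[c]$, and \emph{colorable} if this holds for some $c$.

Embed $E(\xi)$ in $E^{(c)}$ by $\xi\mapsto t_1$. By \eqref{eq: split}, the points of multiplicity $r$ for $E^{(c)}$, with entries in $\Omega$, are the colored points in which each color of $[c]$ occurs $r$ times. Any colored point with colors in $[c]$ is a direct summand of such a point: take the direct sum of its $c$ images under automorphisms of $\Omega$ over $\kappa$ that permute $t_1,\dotsc,t_c$ cyclically. This has three consequences.
\begin{enumerate}
\item[(C1)] A pencil is $c$-colorable if and only if it is full over $E^{(c)}$.
\item[(C2)] Finitely many $c$-colorable pencils are invertible at a common colored point with colors in $[c]$.
\item[(C3)] If the corner is invertible and the Schur complement is nonzero at a colored point with colors in $[c]$, then the pencil is $c$-colorable (by Lemma \ref{th: regular}(a)).
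\end{enumerate}

The next lemma shows that one more inversion needs only a few more colors. The space $S$ in it is a shrunk subspace, as in \cite{FR04}, and it is built in the manner of the Wong sequences of \cite{IQS17}. Put $\ell(n)=\lceil\log(n+1)\rceil^2$.

\begin{lemm}\label{th: dichotomy}
Let $M=Q_1+\sum_xQ_xx$ be a pencil of size $n$ over $E(\xi)$ whose corner is $c$-colorable. Then one of the following holds.
\begin{enumerate}
\item[(a)] The pencil $M$ is $(c+\ell(n))$-colorable.
\item[(b)] There is a subspace $S\subseteq\kappa^n$, containing a vector with last coordinate $1$, such that the columns $Q_xu$ \textup{(}$x\in X\cup\{1\}$, $u\in S$\textup{)} span a right $E(\xi)$-space of dimension less than $\dim S$.
\end{enumerate}
In case {\rm(b)}, $M$ is not colorable.
\end{lemm}

\begin{proof}
In case (b), at any colored point acting on a space $V$, the pencil maps $S\otimes V$ into a space of smaller dimension. This proves the last assertion.

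Take a list of $d$ colors from $[c]$ for which $M^\circ$ is invertible somewhere. Let $P$ be the colored point with these colors whose matrices have new indeterminates $y$ as their coordinates in a $\kappa$-basis of $E\otimes\Mat_d(\kappa)$. Put $K=\kappa(t_1,\dotsc,t_c,y)$ and $\B=E\otimes\Mat_d(K)$. Then $M(P)$ is a matrix over $\B$ with invertible corner. Define $R,v,w,G$ as in \eqref{eq: Rvw}. If $G\ne0$, then (a) holds by (C3), so assume $G=0$. For $x\in X$ put
\[
B_x=-RQ_x\in\Mat_n(\B)\qquad\text{and}\qquad\beta_x=wQ_x\in\B^{1\times n}.
\]
We apply $\kappa$-linear forms $\phi\colon\B\to\kappa$ to matrices entry by entry. Let $S\subseteq\kappa^n$ be the smallest subspace that contains all the $\phi(v)$ and is stable under all the $\phi(B_x)$. It is spanned by products with at most $n-1$ factors $\phi(B_x)$. It contains a vector with last coordinate $1$, and we have $v\in S\otimes\B$ and $B_xS\subseteq S\otimes\B$.
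\smallskip

\emph{(i):\, Suppose that $\beta_xS=0$ for all $x\in X$.\,} Let $U=M(P)(S\otimes\B)$, a right $\B$-module. For $u\in S$ and $x\in X$, formula \eqref{eq: MR} gives $Q_xu=-M(P)B_xu\in U$. Then also $Q_1u=M(P)u-\sum_xQ_xuY_x\in U$. Since $M(P)v=0$ and the last entry of $v$ is $1$,
\[
\dim_KU\le(\dim S-1)\dim_K\B .
\]
Columns that are independent over $E(\xi)$ contain an invertible square submatrix of maximal size, so they generate a free $\B$-module. Hence (b) holds.
\smallskip

\emph{(ii):\, Suppose not.\,} Then for some $\mu\le n$ and some letters $x_1,\dotsc,x_\mu$, the tensor
\begin{equation}\label{eq: tensor}
\sum_{i_1,\dotsc,i_\mu}(\beta_{x_1})_{i_1}\otimes(B_{x_2})_{i_1i_2}\otimes\dotsb\otimes(B_{x_\mu})_{i_{\mu-1}i_\mu}\otimes v_{i_\mu}\ \in\ \B^{\otimes_\kappa(\mu+1)}
\end{equation}
is nonzero. Taking one suitable $K$-coordinate of $\B$ in each factor, we get a nonzero element of $K^{\otimes(\mu+1)}$ of width at most $n$. Lemma \ref{th: colors} now gives $\kappa$-embeddings of $K$ in $\Omega$ that carry $P$ to colored points $P_0,\dotsc,P_\mu$ with colors in $[c+\ell(n)]$, and that carry \eqref{eq: tensor} to a nonzero tensor over $\Omega$. The corner of $M$ is invertible at each $P_j$. As $E\otimes\Mat_d(\Omega)$ is a full matrix algebra, there are matrix units $H_1,\dotsc,H_\mu$ in it with
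\begin{equation}\label{eq: product}
\beta_{x_1}(P_0)\,H_1\,B_{x_2}(P_1)\,H_2\dotsb B_{x_\mu}(P_{\mu-1})\,H_\mu\,v(P_\mu)\neq0 .
\end{equation}
Form $P_0\oplus\dotsb\oplus P_\mu$ and, for each $j$, add $H_j$ to the matrix of $x_j$ in block $(j-1,j)$. At this colored point the corner of $M$ is invertible. By \eqref{eq: perturb}, block $(0,\mu)$ of the Schur complement is \eqref{eq: product}. So (a) holds by (C3).
\end{proof}

\subsection{Reduction of towers}\label{sec: models}
We treat reduction modulo $\hbar$ and reduction modulo a prime together.

\begin{defi}\label{def: degeneration}
Let $E$ be a base of degree $a$ with center $k$. A \emph{degeneration} of $E$ consists of the following data.
\begin{enumerate}
\item A local inclusion $\OO\subseteq\OO'$ of discrete valuation rings, with residue fields $\kappa\subseteq\Omega$ of characteristic $p>0$. We let $\pi$ be a uniformizer of $\OO$ and require $k\subseteq\OO[1/\pi]$.
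\item A base $\bar E$ of degree $a$ with center $\kappa$, and an $\OO$-algebra $\D\supseteq\OO$ with $\D/\pi\D=\bar E(\xi)$, in which each nonzero element is a unit times a power of $\pi$. The skew field $\D[1/\pi]$ contains $E$ as a $k$-subalgebra.
\item A power $N\geq1$ of $p$ and, for each color $j$, an $\OO$-algebra map $\rho_j\colon\D\to\Mat_{aN}(\OO')$ whose reduction is $q\mapsto\bar q(t_j)\otimes I_N$. On $E$, all the $\rho_j$ induce the map $q\mapsto q\otimes I_N$ given by one splitting of $E$.
\end{enumerate}
\end{defi}

\begin{exam}\label{ex: weyl}
Let $k$ have characteristic $p$, let $N\geq p$ be a power of $p$, and let $\W$ be as in Section \ref{sec: weyl}. Take $\OO=k[\hbar]_{(\hbar)}$, $\OO'=\Omega[[\tau]]$ and $\bar E=E$. Let $\D$ be the localization of $E\otimes_k\W$ at the elements of $k[\hbar,\xi_1^p,\dotsc,\xi_{2e}^p]$ not divisible by $\hbar$. It is finite and free over a discrete valuation ring with uniformizer $\hbar$, and $\D/\hbar\D=E(\xi)$ is a division ring. So the elements outside $\hbar\D$ are units. The maps $\rho_j$ of Section \ref{sec: weyl} extend to $\D$, and (3) follows from Lemma \ref{th: weyl}(a).
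\end{exam}

\begin{exam}\label{ex: mod p}
Let $E=k$ be finitely generated and transcendental over $\mathbb Q$, and let $p$ be a prime. As in the proof of Theorem \ref{th: series}, $k$ is the fraction field of a discrete valuation ring $\OO$ whose residue field $\kappa$ is infinite of characteristic $p$. Let $\OO'$ be a discrete valuation ring extending $\OO$ with residue field $\Omega$. Take one indeterminate $\xi$, and put $\bar E=\kappa$, $\D=\OO[\xi]_{(\pi)}$ and $N=1$. Let $\rho_j$ send $\xi$ to a lift of $t_j$.
\end{exam}

Fix a degeneration. An \emph{integral point} consists of colors $\gamma_1,\dotsc,\gamma_d$ and matrices $H_x$ of size $b=aNd$ over $\OO'$. We evaluate a pencil over $\D[1/\pi]$ there by
\[
x\mapsto H_x,\qquad q\mapsto\diag\bigl(\rho_{\gamma_1}(q),\dotsc,\rho_{\gamma_d}(q)\bigr).
\]
If the pencil has coefficients in $\D$, this value reduces to the value of the reduced pencil at a colored point in which each $\gamma_i$ is repeated $N$ times. Every colored point of that kind lifts to an integral point.

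Fix also a tuple $A\in\D^X$ and an integer $\nu\geq0$. For a pencil $M=Q_1+\sum_xQ_xx$ over $E$, put
\[
M^\sharp=\Bigl(Q_1+\sum_xQ_xA_x\Bigr)+\sum_x\pi^\nu Q_x\,x .
\]
The value of $M^\sharp$ at an integral point is $M(Z)$, where $Z$ is the point of multiplicity $Nd$ given by
\begin{equation}\label{eq: shift}
Z_x=\diag\bigl(\rho_{\gamma_1}(A_x),\dotsc,\rho_{\gamma_d}(A_x)\bigr)+\pi^\nu H_x .
\end{equation}

We allow four \emph{moves} on pencils over $\D[1/\pi]$: permuting the rows, adding to a row a left multiple of another row by a constant, multiplying a row or column by $\pi^{\pm1}$, and multiplying on the right by an invertible matrix over $\OO$. A sequence of moves multiplies the determinant at each integral point of size $b$ by $\theta^b$, where $\theta\in\OO[1/\pi]$ is nonzero and does not depend on the point. A \emph{model} of $M$ is a pencil over $\D$, obtained from $M^\sharp$ by moves, whose reduction is colorable. We construct models by the method of elementary modifications due to Langton \cite{Lan75}.

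\begin{lemm}\label{th: model}
Every full pencil $M$ over $E$ has a model. If $M^\circ$ is also full, then $M$ has a model whose corner is a model of $M^\circ$.
\end{lemm}

\begin{proof}
Induct on the size $n$, the empty pencil being its own model. By Lemma \ref{th: regular}(b), it is enough to prove the second assertion. Apply to $M^\sharp$ the moves that produce a model of $M^\circ$. Then multiply the last row and column by powers of $\pi$ to clear denominators. We get a pencil $M'$ over $\D$ whose corner is a model of $M^\circ$. Suppose that its reduction $\bar M'$ is not colorable. Then Lemma \ref{th: dichotomy}(b) gives a subspace $S\subseteq\kappa^n$, of dimension $m$, say.

Multiply $M'$ on the right by an invertible matrix over $\OO$ with last row $(0,\dotsc,0,1)$, chosen so that $S$ becomes the coordinate subspace with indices $1,\dotsc,m-1,n$. Call the columns with these indices \emph{special}. Place the special columns of all the coefficients of $\bar M'$ side by side. The resulting matrix over $\bar E(\xi)$ has rank at most $m-1$. Its first $n-1$ rows already have rank $m-1$; otherwise the first $m-1$ columns of the corner of $\bar M'$ would fail to be injective at every colored point. So we may permute the first $n-1$ rows of $M'$, and then add $\D$-multiples of the first $m-1$ rows to the others, to make rows $m,\dotsc,n$ divisible by $\pi$ in the special columns.

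Now multiply the $n-m$ other columns by $\pi$, and divide the $n-m+1$ rows $m,\dotsc,n$ by $\pi$. The pencil still has coefficients in $\D$. The reduction of its corner was block upper triangular, and it is now block lower triangular with the same diagonal blocks. Thus the corner is still a model of $M^\circ$. Up to a unit, the determinant of $M'$ at an integral point of size $b$ has been divided by $\pi^b$.

For fixed colors, the points \eqref{eq: shift} are Zariski dense among the points of multiplicity $Nd$. As $M$ is full, there is an integral point where $\det M'\neq0$. That determinant always lies in $\OO'$, so the step above can be repeated only finitely often. When it can no longer be made, we have the required model.
\end{proof}

\begin{prop}\label{th: reduction}
Let $\T$ be a tower of size $n$ and height $h$ over $E$, and fix a degeneration of $E$. Let $0\le h_0\le h$, and let $A\in\D^X$ be such that $M(A)$ is invertible over $\D[1/\pi]$ for all $M$ in $\T_0,\dotsc,\T_{h_0}$. Let $c\geq1+h\,\ell(n)$. Then there is a tower $\bar\T$ over $\bar E^{(c)}$, of size $n$ and height $h-h_0$, such that for every $r\ge1$,
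\[
\bar\T\text{ is $rN$-full}\ \Longrightarrow\ \T\text{ is $crN$-full}.
\]
\end{prop}

\begin{proof}
\emph{(i):\, Choice of models.\,} For $M$ in $\T_0,\dotsc,\T_{h_0}$, row moves turn the constant term $M(A)$ of $M^\sharp$ into a diagonal matrix of units of $\D$. Take $\nu$ so large that these moves leave the other coefficients divisible by $\pi$. This gives a model $M'$ with constant reduction. For $M$ at a higher level, $M^\circ$ is full by \eqref{eq: tower}, and we take a model $M'$ whose corner is a model of $M^\circ$. In both cases write $\bar M$ for the reduction of $M'$. Let $\bar\T_0$ consist of the $\bar M$ coming from levels at most $h_0$, and let $\bar\T_j$, for $j\geq1$, consist of those coming from level $h_0+j$.
\smallskip

\emph{(ii):\, The determinant identities.\,} Let $M$ lie above level $h_0$. By \eqref{eq: tower} and \eqref{eq: shift}, there is a nonzero $\theta\in\OO[1/\pi]$ such that
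\[
\det(M')^\circ=\theta^b\det M_1'\dotsb\det M_l'
\]
at each integral point of size $b$. By (C2), the reductions of these pencils are all invertible at some colored point. The direct sum of $N$ copies of that point lifts, so $\theta$ is a unit. Now let $P$ be any colored point, with matrices of size $b_0$. Lift the direct sum of $N$ copies of $P$ and reduce the identity. This gives the $N$th power of
\begin{equation}\label{eq: reduced}
\det\bar M^\circ(P)=\bar\theta^{\,b_0}\det\bar M_1(P)\dotsb\det\bar M_l(P).
\end{equation}
Since $N$ is a power of the characteristic of $\Omega$, \eqref{eq: reduced} itself holds. Adjoin the constant $1\times1$ pencil $\bar\theta$ to $\bar\T_0$. Then \eqref{eq: reduced} has the form \eqref{eq: tower}, and it holds in particular at the points of $\bar E^{(c)}$.
\smallskip

\emph{(iii):\, Counting colors.\,} We claim that the pencils of $\bar\T_j$ are $(1+j\,\ell(n))$-colorable. For $j=0$ they are invertible constants. For $\bar M\in\bar\T_j$ with $j\geq1$, the corner is $(1+(j-1)\ell(n))$-colorable by induction, (C2) and \eqref{eq: reduced}. Since $\bar M$ is colorable, case (a) of Lemma \ref{th: dichotomy} holds, which proves the claim. By (C1), all these pencils are full over $\bar E^{(c)}$. So $\bar\T$ is a tower.
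\smallskip

\emph{(iv):\, Lifting.\,} If $\bar\T$ is $rN$-full, then its pencils are invertible at a colored point in which each color of $[c]$ occurs $rN$ times. At a lift of this point every model $M'$ is invertible. Hence every pencil of $\T$ is invertible at the corresponding point \eqref{eq: shift}, which has multiplicity $crN$.
\end{proof}

\subsection{Halving the height}\label{sec: halving}

\begin{prop}\label{th: halving}
Let $E$ be a base of degree $a$ and characteristic $p>0$. Let $i\geq0$, and let $c\geq1+2^i\ell(n)$ and $N_0\geq p$ be powers of $p$. Suppose that, over every field of characteristic $p$, each nonzero series of Hankel rank at most $ac^in+1$ is nonzero in size $N_0$. Then every tower of size $n$ and height $2^i$ over $E$ is $c^iN_0$-full.
\end{prop}

\begin{proof}
We induct on $i$, for all bases at once. Let $i=0$ and $M\in\T_1$. By \eqref{eq: tower}, the corner of $M$ is invertible at every point, including the origin. Split $E$ over $\Omega$ and replace each letter by an $a\times a$ matrix of new letters. Points of multiplicity $r$ then correspond to tuples of $r\times r$ matrices for the new letters. Apply \eqref{eq: perturb} to the constant term of $M$, with $\Delta$ the linear part. It expresses the Schur complement as an $a\times a$ matrix of series, each of Hankel rank at most $an+1$. As $M$ is full, one of these series is nonzero, hence nonzero in size $N_0$. By Lemma \ref{th: regular}(a), $M$ is $N_0$-full.

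Let $i\geq1$, and put $h_0=2^{i-1}$ and $N=c^{i-1}N_0$. By induction, the tower $\T_0,\dotsc,\T_{h_0}$ is $N$-full. Take the degeneration of Example \ref{ex: weyl} for this $N$. The proof of Lemma \ref{th: weyl}(b) shows that $\rho_1(E\otimes\W)$ spans $\Mat_{aN}\bigl(\Omega((\tau))\bigr)$, so it is Zariski dense. Hence there is a tuple $A$ in $E\otimes\W$ such that all pencils of these levels are invertible at $\rho_1(A)$. Their values at $A$ then have no kernel over the skew field $\D[1/\hbar]$, so they are invertible.

Proposition \ref{th: reduction} gives a tower $\bar\T$ of size $n$ and height $2^{i-1}$ over $E^{(c)}$. This base has degree $ac$, and $(ac)c^{i-1}=ac^i$. So the induction hypothesis applies a second time, and $\bar\T$ is $N$-full. It follows that $\T$ is $cN$-full.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th: main}]
Let $\varphi$ be the expression. By Theorem \ref{th: Amitsur}, we may replace $k$ by any field containing the scalars of $\varphi$. So assume that $k$ is infinite and, in characteristic zero, that it is as in Example \ref{ex: mod p}.

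For each subexpression $\psi\inv$ of the valid expression $\varphi\inv$, let $\psi'$ be the rewriting of $\psi$ given by Lemma \ref{th: balance}. Let $\T$ be the union, level by level, of the towers of the expressions $(\psi')\inv$. After adding empty levels, $\T$ has height $2^i$ and size $n$, where $i$ and $n$ depend only on $s$ and satisfy
\[
2^i=O(\log s)\qquad\text{and}\qquad\log n=O(\log^2s).
\]
Let $c$ be the least power of $p$ that is at least $1+2^i\ell(n)$; thus $c=O(p\log^5s)$. By Theorem \ref{th: series}, there is a power $N_0\geq p$ of $p$, of size $(\log s)^{O(\log\log s)}$, that serves for Hankel rank $c^{i+1}n+1$ in characteristic $p$. Put $d=c^{i+1}N_0$. This number satisfies the bound in the theorem.

In characteristic $p$, Proposition \ref{th: halving} shows that $\T$ is $c^iN_0$-full, hence $d$-full. In characteristic zero, apply Proposition \ref{th: reduction} to Example \ref{ex: mod p}, with $h_0=0$ and $A=0$. The tower $\bar\T$ lies over a base of degree $c$ and characteristic $p$. It is $c^iN_0$-full by Proposition \ref{th: halving}, so again $\T$ is $d$-full.

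By Lemma \ref{th: expression tower}, all the $\psi'$ are defined and invertible on a nonempty Zariski open set of tuples $Z$ of size $d$. Now work outward through $\varphi\inv$. Once $\psi$ is known to be defined at $Z$, Theorem \ref{th: Amitsur} gives $\psi(Z)=\psi'(Z)$, so $\psi\inv$ is defined at $Z$ as well. In the end $\varphi\inv$ is defined at $Z$, as required.
\end{proof}

\section{Applications to Identities and the Word Problem}\label{sec: applications}

Read backward, our theorems are lower bounds for identities of matrices. Read forward, they give an algorithm.

\subsection{Identities of matrices are long}

\begin{coro}\label{th: long}
There is an $\epsilon>0$, depending only on the characteristic of $k$, such that the following hold for all large $d$.
\begin{enumerate}
\item[(a)] Every nonzero polynomial identity of size $d$ has Hankel rank at least $\exp\exp\bigl(\epsilon\sqrt{\log d}\,\bigr)$. The same bound holds for the number of nodes of any branching program computing it.
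\item[(b)] In characteristic zero, a valid expression that is nonzero in the free field, but vanishes on $d\times d$ matrices wherever it is defined, has length at least $\exp\exp\bigl(\epsilon\sqrt{\log d}\,\bigr)$.
\end{enumerate}
\end{coro}

\begin{proof}
Part (a) restates Theorem \ref{th: series}. For (b), let $s$ be the length and apply Theorem \ref{th: main} with $p=2$ and with $p=3$. The expression is invertible in two coprime sizes $d_2$ and $d_3$. By taking direct sums, it is invertible in every size that is at least $d_2d_3$. Hence $\log d<\log(d_2d_3)=O\bigl((\log\log s)^2\bigr)$.
\end{proof}

\subsection{The word problem for straight-line programs}
A \emph{straight-line program} (or circuit with division) is a list of steps. Each step is a letter, one of $0,\pm1$, the sum or product of two earlier steps, or the inverse of an earlier step. A program with $s$ steps unfolds to an expression of length less than $2^s$, so the linear bound of \cite{DM17} gives a test that takes exponential time. The testing problem for such programs is raised in \cite{HW15}; for the case without inverses, see \cite{BW05,AJMR19}.

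\begin{coro}\label{th: word problem}
There is a randomized algorithm, with one-sided error and running time $s^{O(\log s)}$, that decides whether a program with $s$ steps is valid and nonzero in the free field over $\mathbb Q$.
\end{coro}

\begin{proof}
Let $d=s^{O(\log s)}$ be the size given by Theorem \ref{th: main} for length $2^s$. Choose random integer $d\times d$ matrices $Z$ and a random prime $q$. Run the program on $Z$ modulo $q$, and accept if every step is defined and the output is invertible.

Let $\varphi$ be the unfolded expression. Form the pencils of Lemma \ref{th: expression tower} for the inverses in $\varphi\inv$; they have integer coefficients, and they make sense whether or not $\varphi$ is valid. Let $\Theta$ be the product of their determinants on generic $d\times d$ matrices. The algorithm accepts exactly when $q\nmid\Theta(Z)$. If $\varphi$ is invalid or zero, then $\Theta=0$ by Theorem \ref{th: Amitsur}. Otherwise $\Theta\neq0$ by Theorem \ref{th: main}, and $\Theta$ has degree $2^{O(s)}d$. By the Schwartz--Zippel lemma, entries with $O(s+\log d)$ bits make $\Theta(Z)\ne0$ with high probability. This integer has $2^{O(s)}d^{O(1)}$ bits, so a random prime with $O(s+\log d)$ bits is unlikely to divide it.
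\end{proof}

\appendix

\section{Limits to Further Improvement}\label{sec: sharp}

The standard polynomial $S_{2m}=\sum_\sigma\operatorname{sgn}(\sigma)\,x_{\sigma(1)}\dotsb x_{\sigma(2m)}$ vanishes on matrices of size at most $m$ \cite{AL50}. It is a signed sum of $\binom{2m}m$ products of two standard polynomials of degree $m$. For $m$ a power of $2$, iterating this gives an expression of length $2^{O(m)}$. Its Hankel rank is $2^{2m}$. Hence neither Theorem \ref{th: series} nor Theorem \ref{th: main} can be improved beyond logarithmic size.

The height of a tower cannot be left out of Proposition \ref{th: halving}. Derksen and Makam \cite{DM18} give full pencils of size $n$ that are invertible only on matrices of size at least of order $\sqrt n$. For this reason Theorem \ref{th: main} cannot be deduced from any bound that holds for all pencils.

\section{Extensions \& Open Problems}\label{sec: problems}

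Each halving in Sections \ref{sec: series} and \ref{sec: expressions} multiplies the size by the number of colors. Lemma \ref{th: colors} does not hold with boundedly many colors: the polynomial $\prod_{i<j\le m}(\xi_i-\xi_j)$ has width at most $2^m$ and needs $m$ of them. So a further idea seems necessary to remove the factor $\log\log s$ from the exponent.

\begin{prob}
Do matrices of size $(\log s)^{O(1)}$ suffice in Theorem \ref{th: main}?
\end{prob}

A positive answer would make the algorithm of Corollary \ref{th: word problem} run in polynomial time. Our sizes are also powers of $p$, and our constants grow with $p$ for that reason.

\begin{prob}
Can the constants in Theorems \ref{th: series} and \ref{th: main} be chosen independently of the characteristic?
\end{prob}

\end{document}
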